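\documentclass[12pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand\CA{\mathcal{A}}
\newcommand\Cc{\mathcal{C}}
\newcommand\Ee{\mathcal{E}}
\newcommand\Mm{\mathcal{M}}
\newcommand\Nn{\mathcal{N}}
\newcommand\Rr{\mathcal{R}}
\newcommand\Ss{\mathcal{S}}
\newcommand\eps{\varepsilon}

\newtheorem{theorem}{\textsc{Theorem}}[section]
\newtheorem{lemma}{\textsc{Lemma}}[section]
\newtheorem{prop}[lemma]{\textsc{Proposition}}

\begin{document}

\title{Disjoint chains in the divisor graph\\ and Buchstab's function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Two positive integers are joined in the divisor graph when one of them divides the other. We denote this relation by $\Rr_f$. Its restriction to the integers $\le x$ is contained in the relation $\Rr_g^x$, which holds between $a$ and $b$ when their least common multiple $[a,b]$ is at most $x$. For either relation, a \emph{chain} is a finite sequence of distinct integers $\le x$ in which consecutive terms are related. The \emph{length} $\ell(\Cc)$ of a chain $\Cc$ is its number of terms. The greatest possible length is written $f(x)$ for $\Rr_f$ and $g(x)$ for $\Rr_g^x$.

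The first estimates for these functions are due to Pomerance \cite{Pom}, Pollington \cite{Pol} and Tenenbaum \cite{Ten}. Saias \cite{Sai2} found their order of magnitude:
\begin{equation}\label{one}
f(x)\asymp g(x)\asymp x/\log x\qquad(x\ge2).
\end{equation}
He later conjectured that $f(x)(\log x)/x$ has a limit (this is part of Conjecture~F of \cite{Sai5}). Weingartner \cite{Wei} showed that this quantity eventually exceeds $0.76$.

Erd\H{o}s asked what is gained by using several chains. For real $x,y\ge1$, let $F(x,y)$ and $G(x,y)$ be the greatest number of integers $\le x$ that can be covered by at most $y$ disjoint chains, for $\Rr_f$ and $\Rr_g^x$ respectively. Put $\log^+t=\max(\log t,1)$. The main theorem of Saias \cite{Sai6} states that
\begin{equation}\label{saias}
F(x,y)\asymp G(x,y)\asymp \frac{x}{\log^+(x/y)}\qquad(x\ge y\ge1).
\end{equation}

Our purpose is to replace \eqref{saias} by an asymptotic formula in the whole range. Let $\omega$ be Buchstab's function: it is continuous on $[1,\infty)$, with $u\omega(u)=1$ for $1\le u\le2$ and $(u\omega(u))'=\omega(u-1)$ for $u>2$. It takes its values in $[1/2,1]$ and tends to $e^{-\gamma}$, where $\gamma$ is Euler's constant.

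\begin{theorem}\label{T1}
There are constants $0<c_f\le c_g$ such that, uniformly for $y\ge1$ and $z:=x/y\ge3$, and with $u=\log x/\log z$,
\begin{align*}
F(x,y)&=\frac{x}{\log z}\Big\{c_f\,\omega(u)+O\Big(\frac{\log\log z}{\log z}\Big)\Big\},\\
G(x,y)&=\frac{x}{\log z}\Big\{c_g\,\omega(u)+O\Big(\frac{\log\log z}{\log z}\Big)\Big\}.
\end{align*}
\end{theorem}

The case $y=1$ identifies $c_f$ and $c_g$ as the limits of $f(x)(\log x)/x$ and $g(x)(\log x)/x$. We do not evaluate these constants, nor decide whether they are equal. They cancel, however, from the answer to Erd\H{o}s's question:
$$
\frac{F(x,y)}{f(x)}\sim\frac{G(x,y)}{g(x)}\sim u\,\omega(u)\qquad(x/y\to\infty).
$$
Thus $F(x,y)\sim f(x)$ if and only if $y\le x^{1/2+o(1)}$. For $1/2\le\alpha\le2/3$, the ratio $F(x,x^\alpha)/f(x)$ tends to $1+\log(\alpha/(1-\alpha))$.

Next let $R(x,z)$ and $T(x,z)$ be the greatest number of integers $\le x$ that can be covered by disjoint chains of length exactly $z$, for $\Rr_f$ and $\Rr_g^x$ respectively. The second theorem of \cite{Sai6} says that both have order $x/\log^+z$ for $z\le f(x)$. They are multiples of $z$, which accounts for the integer part in our next formula.

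\begin{theorem}\label{T2}
Uniformly for integers $z$ with $3\le z\le x$, and with $u=\log x/\log z$,
$$
R(x,z)=z\left\lfloor\frac{x}{z\log z}\Big\{c_f\,\omega(u)+O\Big(\frac{\log\log z}{\log z}\Big)\Big\}\right\rfloor .
$$
The same holds for $T(x,z)$ with $c_g$ in place of $c_f$.
\end{theorem}

The main term of Theorem~\ref{T1} is the same for $y=1$ and for $y=\sqrt x$. The following result therefore shows that the error term is best possible: $O$ cannot be replaced by $o$ uniformly as $z\to\infty$.

\begin{theorem}\label{T3}
For large $x$,
$$
F(x,\sqrt x)-f(x)\asymp G(x,\sqrt x)-g(x)\asymp\frac{x\log\log x}{\log^2x}.
$$
\end{theorem}

Finally we include the case where $x/y$ stays bounded.

\begin{theorem}\label{T4}
For every real $z\ge1$ the limit $\varphi_f(z)=\lim_{x\to\infty}F(x,x/z)/x$ exists, and for $z\ge3$ it equals $\{c_fe^{-\gamma}+O(\log\log z/\log z)\}/\log z$. As $x\to\infty$ we have, uniformly for $1\le y\le x$,
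$$
F(x,y)\sim e^\gamma\,\omega\Big(\frac{\log x}{\log^+(x/y)}\Big)\,\varphi_f(x/y)\,x.
$$
Moreover $R(x,z)/x$ has a limit for each fixed integer $z\ge1$. The analogous statements hold for $G$ and $T$.
\end{theorem}

The main tool is a way of joining many chains into one with very little loss (Section~4). We replace each prime from some $q$ onwards by the next prime. This barely increases the integers involved, and it leaves all the multiples of $q$ free to serve as connectors. An Euler circuit then gives the order in which to run through the chains. From earlier work we use \eqref{one}, \eqref{saias}, and an estimate of Weingartner for integers with dense divisors.

\section{The Schinzel--Szekeres set $\CA(x)$ and sifted integers}

We fix one of the two relations, and write $h,H,V$ for $f,F,R$ or for $g,G,T$. A chain of integers $\le x$ for this relation is called a chain \emph{of level} $x$, and a pair of consecutive terms is a \emph{link}. In both cases the following facts hold. Every link $\{n,n'\}$ satisfies $[n,n']\le x$. A chain of level $x$ is also one of any higher level. Multiplication by $m$ maps the chains of level $x/m$ onto the chains of level $x$ made of multiples of $m$.

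The letters $p,q,r$ denote primes. For $n=p_1\cdots p_k>1$ with $p_1\ge\dots\ge p_k$, put $\Omega(n)=k$, $P^+(n)=p_1$, $P^-(n)=p_k$ and
$$
S(n)=\max_{1\le j\le k}p_1\cdots p_{j-1}p_j^2 .
$$
Put also $\Omega(1)=0$, $P^+(1)=S(1)=1$ and $P^-(1)=\infty$. The set $\CA(x)=\{n:S(n)\le x\}$ goes back to Schinzel and Szekeres \cite{SchSze}. Note that
\begin{equation}\label{Srec}
S(mp)=\max(S(m),mp^2)\qquad(p\le P^-(m)).
\end{equation}

Let $\Ss(x,w)=\{n\le x:P^+(n)\le w\}$, and let $h(x;w)$ be the greatest length of a chain of level $x$ contained in $\Ss(x,w)$. It is nondecreasing in both variables, and equals $h(x)$ for $w\ge x$. Our error terms are expressed through
$$
\eps(x)=\frac{\log^+\log^+x}{\log^+x},\quad
\Ee(x)=\frac{x\,\eps(x)}{\log^+x},\quad
\Ee(x,w)=\Ee(x)\min\Big(1,\frac{\log w}{\log^+x}\Big)^2 .
$$
We have $\Ee(x,w)\gg x/(\log^+x)^4$ for all $x\ge1$ and $2\le w\le\infty$.

We use freely the theorems of Mertens and the prime number theorem with its classical error term. Let $\Phi(x,w)$ count the $n\le x$ with $P^-(n)>w$. The following estimates are standard (see \cite[Chapters III.5 and III.6]{TenBook}):
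\begin{align}
|\Ss(x,w)|&\ll x\exp\Big(-\frac{\log x}{2\log w}\Big)&&(x\ge w\ge2),\label{psi}\\
\Phi(x,w)+\pi(w)&=\frac{x}{\log w}\,\omega\Big(\frac{\log x}{\log w}\Big)+O\Big(\frac{x}{\log^2w}\Big)&&(x\ge w\ge2),\label{phi}\\
\Phi(x,w)-1&\ll x/\log w&&(x\ge1,\ w\ge\tfrac32).\label{phiup}
\end{align}
Using \eqref{saias} when $k\le\sqrt x$, and $G(x,k)\le x$ otherwise, we also have
\begin{equation}\label{few}
H(x,k)\le G(x,k)\ll \frac{x}{\log^+x}+k\sqrt x\qquad(x,k\ge1).
\end{equation}

Let $D(x,y,z)$ count the $n\le x$ with $S(n)\le ny$ and $P^-(n)>z$. The next lemma is contained in Theorem~8 of Weingartner \cite{Wei}.

\begin{lemma}\label{wei}
There are numbers $c_{y,z}$ with $0\le c_{y,z}\ll\log y/\log z$ such that, uniformly for $x\ge y\ge z\ge3/2$,
$$
D(x,y,z)=1+\pi(y)-\pi(z)+\frac{c_{y,z}\,x}{\log xy}\Big\{1+O\Big(\frac1{\log x}+\frac{\log^2y}{\log^2x}\Big)\Big\}.
$$
\end{lemma}

The following tree is modelled on the chain constructions of \cite{Ten} and \cite[Section~3]{Sai5}.

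\begin{lemma}\label{tree}
Let $Y\ge1$ and let $r$ be prime. There is a tree with vertex set $\{n\in\CA(Y):P^+(n)<r\}$ and all degrees at most $3$, such that every edge $\{n,n'\}$ has $[n,n']\le Y$ and no three edges have the same least common multiple.
\end{lemma}

\begin{proof}
Write a vertex $n>1$ as $mp$ with $p=P^-(n)$. Let $\tilde p$ be the prime preceding $p$, or $1$ if $p=2$. By \eqref{Srec}, $m\tilde p$ is a smaller vertex, which we take as the parent of $n$. This defines a tree rooted at $1$. The only possible children of $v$ are $2v$ and, if $v>1$, the integer obtained from $v$ by replacing one factor $P^-(v)$ by the next prime. The edge from $n$ to its parent has least common multiple $N=n\tilde p\le S(n)\le Y$, and $n$ is either $N$ or $N/P^-(N)$.
\end{proof}

Buchstab's function will enter through the sets
$$
\Nn(x,z)=\{m\le x/z:P^-(m)>z\},\quad \Mm(x,z)=\{m\le x/z:P^-(m)>x/m\}.
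$$
Clearly $\Mm(x,z)\subset\Nn(x,z)$.

\begin{lemma}\label{buch}
For $x\ge z\ge2$ and $u=\log x/\log z$,
$$
\sum_{m\in\Mm(x,z)}\pi(x/m)=\frac{x\,\omega(u)}{\log z}+O\Big(\frac x{\log^2z}\Big).
$$
\end{lemma}

\begin{proof}
Removing the least prime factor from each integer $n>1$ counted by $\Phi(x,z)$ gives
$$
\Phi(x,z)-1=\sum_{m\in\Nn(x,z)}\big\{\pi\big(\min(P^-(m),x/m)\big)-\pi(z)\big\}.
$$
By \eqref{phiup}, $|\Nn(x,z)|\,\pi(z)=\pi(z)+O(x/\log^2z)$. If $m\in\Nn(x,z)\setminus\Mm(x,z)$, the minimum is $p=P^-(m)$, and $m/p\le x/p^2$. By \eqref{phiup} again, the sum of $\pi(p)$ over these $m$ is
$$
\ll\sum_{z<p\le\sqrt x}\frac p{\log p}\Big(1+\frac{x}{p^2\log p}\Big)\ll\frac x{\log^2z}.
$$
The lemma now follows from \eqref{phi}.
\end{proof}

\section{Components}

We say that a link \emph{changes} the prime $p$ if the exponents of $p$ in its two terms differ.

\begin{lemma}\label{cut}
In a chain of level $X$, a link that changes $p$ has a term $\le X/p$. Consequently, in a family of disjoint chains of level $X$, at most $2X/P$ links change some prime $\ge P$.
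\end{lemma}

\begin{proof}
If $p$ has a smaller exponent in $n$ than in $n'$, then $np$ divides $[n,n']\le X$. Each integer belongs to at most two links.
\end{proof}

In this section and the next, $X$ is sufficiently large and
$$
L=\log X,\qquad W=L^{300},\qquad Y=X/W.
$$
Deleting the elements of $\CA(X)$ from a chain of level $X$ leaves pieces that Saias calls components (see \cite{Sai2} and \cite[Section~3]{Sai6}). We need to understand the pieces that are left when only the elements of $\CA(Y)$ are deleted.

Let $n=p_1\cdots p_k\notin\CA(Y)$ with $p_1\ge\dots\ge p_k$, and let $j$ be the least index with $p_1\cdots p_{j-1}p_j^2>Y$. Put
$$
b(n)=p_1\cdots p_j,\qquad p(n)=p_j,\qquad\text{so that}\quad X/b(n)<p(n)W.
$$
We have $b(n)\notin\CA(Y)$. A proper divisor of $b(n)$ has fewer than $j$ prime factors, the $i$th largest being at most $p_i$, so it lies in $\CA(Y)$. Hence no value of the function $b$ divides a different value. If $W$ were $1$, the function $b$ would be constant on each piece, as in \cite{Sai6}. Here it can vary, but only a little.

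\begin{lemma}\label{neigh}
Let $n,n'\notin\CA(Y)$ satisfy $[n,n']\le X$ and $b(n)\ne b(n')$. Then $b(n)p(n)\le XW$. If moreover $p(n)\ge W^3$, then $\Omega(b(n))=\Omega(b(n'))$.
\end{lemma}

\begin{proof}
Write $b,p,b',p'$ for $b(n),p(n),b(n'),p(n')$, and $[b,b']=bd'=b'd\le X$. Then $d,d'>1$, $d\mid b$ and $d'\mid b'$. Therefore
$$
p\le d\le X/b'<p'W,\qquad p'\le d'\le X/b<pW .
$$
It follows that $bp<bd'W\le XW$. If $p\ge W^3$ then $p'>W^2$, so $d<pW^2<p^2$ and $d'<p'W^2<p'^2$. Since $P^-(d)\ge p$ and $P^-(d')\ge p'$, both $d$ and $d'$ are prime.
\end{proof}

\begin{lemma}\label{rigid}
Let $\Cc$ be a chain of level $X$ that avoids $\CA(Y)$, and let $p_*=\max_{n\in\Cc}p(n)$.

\textup{(i)} The part of $n$ composed of primes $>p_*W$ is the same integer $m$ for all $n\in\Cc$. It divides each $b(n)$, and $X/m\ge\ell(\Cc)$.

\textup{(ii)} If $\log p_*\ge L^{2/3}$, then $p(n)\ge p_*^{1/3}$ for all $n\in\Cc$.
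\end{lemma}

\begin{proof}
(i) Every term satisfies $n\ge b(n)>X/(p_*W)$. By Lemma~\ref{cut}, no link changes a prime $>p_*W$. The prime factors of $m$ exceed $p(n)$, so $m\mid b(n)$. Finally, $m$ has at most $X/m$ multiples up to $X$.

(ii) Choose $n_*\in\Cc$ with $p(n_*)=p_*$, and let $j=\Omega(b(n_*)/m)\ge1$. Then $mp_*^j\le X$. Hence $j\le L^{1/3}$ and $W^j\le p_*^{1/3}$. Suppose that $n\in\Cc$ satisfies $\Omega(b(n)/m)=j$. The prime factors of $b(n)/m$ are at most $p_*W$, and one of them is $p(n)$. Thus
$$
X/W<b(n)p(n)\le m(p_*W)^{j-1}p(n)^2\le XW^{j-1}p(n)^2/p_* .
$$
This gives $p(n)\ge p_*^{1/3}\ge W^3$. By Lemma~\ref{neigh}, each neighbour $n'$ of $n$ in $\Cc$ also satisfies $\Omega(b(n')/m)=j$. Starting from $n_*$, we reach every term of $\Cc$ in this way.
\end{proof}

\begin{lemma}\label{long}
Let $L/(8\log L)\le\log w\le L$. Any family of disjoint chains of level $X$, each contained in $\Ss(X,w)\setminus\CA(Y)$ and of length at least $w/W$, covers $O(\Ee(X,w))$ integers.
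\end{lemma}

\begin{proof}
Attach $p_*$ and $m$ to each chain as in Lemma~\ref{rigid}, so that $X/m\ge w/W$.

\medskip\noindent\textbf{First case: the chains with $\log p_*<L^{2/3}$.}
Put $v=\exp(2L^{2/3})\ge p_*W$. For each term $n$, the divisor $d=n/m$ satisfies $P^+(d)\le v$ and $d>X/(mv)\ge\sqrt w$. By Rankin's method, the number of $n\le X$ with such a divisor is at most
$$
Xw^{-1/(2\log v)}\prod_{q\le v}\big(1-q^{-1+1/\log v}\big)^{-1}
\le XL^{O(1)}\exp\Big(-\frac{L^{1/3}}{32\log L}\Big)\ll \frac X{L^{4}}.
$$

\medskip\noindent\textbf{Second case: the remaining chains.}
Let $\mathcal B$ be the set of values of $b(n)$ on these chains. Take $b\in\mathcal B$ and write $p=P^-(b)$. By Lemma~\ref{rigid}(ii), $P_0\le p\le w$, where $P_0=\exp(L^{2/3}/3)$. We also have
\begin{equation}\label{crit}
X/W<bp\le XW .
\end{equation}
Indeed, consider a chain on which the value $b$ occurs. If $b(n)$ is not constant there, the upper bound comes from Lemma~\ref{neigh}. If it is constant, then $X/b\ge w/W\ge p/W$.

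Cut the chains into maximal runs on which $b(n)$ is constant, and let $k_b$ be the number of runs with value $b$. By \eqref{few} and \eqref{crit}, the number of integers covered is at most
\begin{equation}\label{runs}
\sum_{b\in\mathcal B}H(X/b,k_b)\ll\sum_{b\in\mathcal B}\frac{X}{b\log p}+\sum_{b\in\mathcal B}k_b\sqrt{pW}.
\end{equation}
There are at most $XW/w$ chains. A run with value $b$ that does not begin a chain is entered by a link that changes a prime $\ge p$, since otherwise $b(n)$ would keep its value. By Lemma~\ref{cut}, at most $3XW/P$ runs have $p\ge P$, for any $P\le w$. Summing over dyadic ranges of $p$, we see that the last sum in \eqref{runs} is $\ll XW^{3/2}P_0^{-1/2}\ll XL^{-4}$.

We now bound the first sum on the right of \eqref{runs}. Put $U=L/\log w$. Fix an integer $i\ge0$, let $t=2^{-i}\log w$, and consider the $b=ap\in\mathcal B$ with $t/2<\log p\le t$. We may assume that $t\ge\log P_0$. For given $a$, \eqref{crit} confines $p$ to an interval whose endpoints have ratio $W$. The sum of $1/p$ over these primes is $\ll(\log W)/t$.

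The prime factors of $a$ lie in $(e^{t/2},w]$, and we have two lower bounds for their number. First, $a>X/(Wp^2)\ge X/w^3$, so $\Omega(a)\ge U-3$. Second, let $m$ and $p_*$ belong to a chain on which $b$ occurs. The integer $a/m$ exceeds $w/(Wp)^2\ge we^{-4t}$, and its prime factors are at most $p_*W\le p^4\le e^{4t}$. So $4\Omega(a)\ge2^i-4$. Adding these bounds gives $5\Omega(a)\ge U+2^i-7$, whence
$$
\sum_a\frac1a\le e^{7-U-2^i}\prod_{e^{t/2}<q\le w}\Big(1-\frac{e^5}q\Big)^{-1}\ll e^{-U-2^i}2^{149i}.
$$
Therefore
$$
\sum_{b\in\mathcal B}\frac X{b\log p}\ll\frac{Xe^{-U}\log W}{\log^2w}\sum_{i\ge0}2^{151i}e^{-2^i}\ll\Ee(X)\,U^2e^{-U}\ll\Ee(X,w).\qedhere
$$
\end{proof}

\section{Joining chains}

\noindent\textbf{a) Chains with their ends in $\CA(Y)$}

\begin{prop}\label{join}
Let $r\ge W$ be prime. Consider disjoint chains of level $X$, each with both ends in $\CA(Y)$, all of whose terms satisfy $P^+(n)<r$. Their total length is at most $h(X+XL^{-10};r)$.
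\end{prop}

\begin{proof}
Choose a prime $q\in(L^{36},2L^{36}]$, so that $q^8\le W$. Let $\sigma$ be the completely multiplicative function that fixes the primes $<q$ and sends each prime $\ge q$ to the next prime. It is injective, it preserves divisibility and least common multiples, and none of its values is divisible by $q$. By Ingham's theorem \cite{Ing}, the gap after a prime $p$ is $O(p^{2/3})$. Hence
\begin{equation}\label{sigma}
\sigma(n)/n\le\big(1+O(L^{-12})\big)^{2L}\le1+L^{-10}\qquad(n\le X).
\end{equation}

Take the tree of Lemma~\ref{tree} and colour its edges blue. For each of the given chains, add a red edge between its two ends (a loop if it has a single term). Now go through the vertices other than the root, treating children before parents. Whenever the current vertex has odd degree, double the blue edge to its parent. At the end all these vertices have even degree, and therefore so has the root. The resulting connected multigraph has an Euler circuit
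$$
v_1,e_1,v_2,e_2,\dots,v_s,e_s,
$$
where $e_s$ returns to $v_1$. Each vertex has blue degree at most $6$ and red degree at most $2$, so it occurs at most four times among $v_1,\dots,v_s$. At most four blue edges have any given least common multiple. Make the following substitutions in the circuit.
\begin{itemize}
\item Replace the $\alpha$th occurrence of a vertex $v$ by $q^\alpha\sigma(v)$, where $1\le\alpha\le4$.
\item Replace a blue edge $\{v,v'\}$ by $q^\beta\sigma([v,v'])$, where $5\le\beta\le8$, giving different exponents to blue edges with the same least common multiple.
\item Replace a red edge by the image of its chain under $\sigma$, read in the direction of the circuit.
\end{itemize}
The integers obtained are distinct, because $q^j\sigma(n)$ determines $j$ and $n$. Their prime factors are at most $r$. They are at most $X+XL^{-10}$, by \eqref{sigma} and $q^8Y\le X$. Given two consecutive terms, either one divides the other or they form the image of a link under $\sigma$. In the latter case they are related at level $X+XL^{-10}$, again by \eqref{sigma}. We have thus built a single chain that contains the images of all the given ones.
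\end{proof}

\noindent\textbf{b) Arbitrary chains}

\begin{prop}\label{key}
Let $2\le w\le X$. Any $k$ disjoint chains of level $X$ contained in $\Ss(X,w)$ have total length at most
$$
h(X+XL^{-10};w)+2kwL^{-300}+O(\Ee(X,w)).
$$
\end{prop}

\begin{proof}
If $\log w<L/(8\log L)$, then $|\Ss(X,w)|\ll XL^{-4}$ by \eqref{psi}, and we are done. Otherwise let $r$ be the greatest prime $\le w$, so that $r\ge w/2\ge W$. Delete the multiples of $r$. This removes at most $2X/w\le X/W$ terms and leaves $k'\le k+2X/w$ chains.

From each of these that meets $\CA(Y)$, take the segment running from its first to its last term in $\CA(Y)$. By Proposition~\ref{join}, these segments have total length at most $h(X+XL^{-10};w)$. What remains consists of at most $2k'$ chains that avoid $\CA(Y)$. Those of length less than $w/W$ cover at most $2kw/W+4X/W$ integers, and Lemma~\ref{long} applies to the others.
\end{proof}

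\section{Estimation of $h(x)$}

\noindent\textbf{a) Functional inequalities for $h(X;w)$}

\medskip
For $X\ge1$ and $2\le w\le\infty$, put
$$
\Sigma(X;w)=\sum_{p\le\min(w,\sqrt X)}h(X/p;p),\qquad\theta(X;w)=h(X;w)-\Sigma(X;w).
$$
The sets $p\,\Ss(X/p,p)$ are disjoint, so $\Sigma(X;w)\le X$ and $|\theta(X;w)|\le X$. The idea of comparing $h(X;w)$ with $\Sigma(X;w)$ is due to Saias \cite[(1.4)]{Sai5}. We need the following form of the comparison.

\begin{prop}\label{func}
Let $X$ be large, $L=\log X$ and $2\le w\le\infty$. Then
\begin{align}
\Sigma(X;w)&\le h(X+XL^{-9};w)+O(\Ee(X,w)),\label{f1}\\
h(X;w)&\le\Sigma(X+XL^{-9};w)+O(\Ee(X,w)).\label{f2}
\end{align}
\end{prop}

\begin{proof}
The sum $\Sigma(X;w)$ is the total length of at most $\sqrt X$ disjoint chains in $\Ss(X,\min(w,\sqrt X))$. So \eqref{f1} follows from Proposition~\ref{key}.

For \eqref{f2}, take a longest chain in $\Ss(X,w)$ and cut it into maximal runs on which $P^+(n)$ is constant. We may ignore the term $1$. Let $k_p$ be the number of runs with value $p$. Such a run either begins the chain or is entered by a link that changes a prime $\ge p$. By Lemma~\ref{cut},
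\begin{equation}\label{kp}
\sum_{p\ge P}k_p\le3X/P\qquad(P\ge1),
\end{equation}
and hence $\sum_pk_pp\ll XL$. For each $p\le\min(w,\sqrt X)$, divide the corresponding runs by $p$ and apply Proposition~\ref{key} in $\Ss(X/p,p)$. Since $\log(X/p)\ge L/2$, all these runs together have length at most
$$
\Sigma(X+XL^{-9};w)+O\Big(\frac1{L^{300}}\sum_pk_pp+\frac{X\log L}{L^4}\sum_{p\le\min(w,\sqrt X)}\frac{\log^2p}p\Big).
$$
The error term is $O(\Ee(X,w))$.

Runs with $p>\sqrt X$ occur only when $w>\sqrt X$, and then $\Ee(X,w)\asymp\Ee(X)$. By \eqref{few} and \eqref{kp}, their total length is
$$
\ll\sum_{\sqrt X<p\le L\sqrt X}\Big(\frac X{pL}+k_pX^{1/4}\Big)+\frac{\sqrt X}L\sum_{p>L\sqrt X}k_p\ll\frac{X\log L}{L^2}.\qedhere
$$
\end{proof}

\begin{lemma}\label{mean}
For $\xi\ge1$, $(\log^+\xi)^{-3}\le\delta\le1$ and $2\le w\le\infty$,
$$
\frac1{\delta\xi}\int_\xi^{(1+\delta)\xi}|\theta(X;w)|\,dX\ll\Ee(\xi,w).
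$$
\end{lemma}

\begin{proof}
We may assume that $\xi$ is large. The function $N(X)=h(X;w)+\Sigma(X;w)$ is nondecreasing and at most $2X$. Put $\eta=2\xi(\log\xi)^{-9}$. For $\xi\le X\le2\xi$, Proposition~\ref{func} gives
$$
|\theta(X;w)|\le N(X+\eta)-N(X)+O(\Ee(\xi,w)).
$$
The integral of $N(X+\eta)-N(X)$ over $[\xi,2\xi]$ is at most $\eta N(2\xi+\eta)\ll\xi^2(\log\xi)^{-9}$, which is $O(\delta\xi\,\Ee(\xi,w))$.
\end{proof}

\noindent\textbf{b) A mean value of $h$}

\begin{lemma}\label{I}
There is a constant $c$ such that, for large $x$,
$$
I(x):=\int_1^xh(t)\frac{dt}t=\frac{cx}{\log x}+O(\Ee(x)).
$$
\end{lemma}

\begin{proof}
By \eqref{Srec}, each element $>1$ of $\CA(t)$ can be written uniquely as $ap$ with $a\in\CA(t)$ and $p\le\min(P^-(a),\sqrt{t/a})$, and all such products lie in $\CA(t)$. The following sum therefore telescopes:
$$
\sum_{a\in\CA(t)}\theta(t/a;P^-(a))=h(t)\qquad(t\ge1).
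$$
Integrate against $dt/t$ and put $t=aX$. The conditions on $a$ become $a\le x/X$ and $S(a)\le aX$. If $a=mp$ with $p=P^-(a)$, the second condition says that $p\le X$ and $S(m)\le mXp$. Hence
$$
I(x)=\int_1^x\Big\{\theta(X;\infty)+\sum_{p\le\min(X,x/X)}\theta(X;p)\,D\Big(\frac x{Xp},Xp,p-\frac12\Big)\Big\}\frac{dX}X .
$$
We apply Lemma~\ref{mean} with $\delta=1$ on dyadic intervals. The term $\theta(X;\infty)$ contributes $O(\Ee(x))$. By \eqref{phiup}, the contribution of the sum over $p$ on an interval $[\xi,2\xi]$ with $x^{1/8}\le\xi\le x$ is
$$
\ll\frac{\xi\log\log x}{\log^4x}\sum_{p\le x/\xi}\Big(1+\frac x{\xi p\log p}\Big)\log^2p\ll\frac{x\log\log x}{\log^3x}.
$$
So the range $X>x^{1/8}$ contributes $O(\Ee(x))$ as well.

For $p\le X\le x^{1/8}$, Lemma~\ref{wei} gives
$$
D\Big(\frac x{Xp},Xp,p-\frac12\Big)=\frac{c_{Xp,p-1/2}\;x}{Xp\log x}\Big\{1+O\Big(\frac1{\log x}+\frac{\log^2X}{\log^2x}\Big)\Big\}+O(x^{1/4}).
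$$
The last error contributes $O(\sqrt x)$ to $I(x)$. The number $c_{y,z}$ is nondecreasing in $y$, because $D(x,y,z)$ is, and so it is measurable in $y$. For $j\ge1$ we have
$$
\int_{2^j}^{2^{j+1}}\sum_{p\le X}\frac{c_{Xp,p-1/2}}p\,|\theta(X;p)|\,\frac{dX}{X^2}\ll\frac j{2^j}\sum_{p\le2^{j+1}}\frac{\Ee(2^j,p)}{p\log p}\ll\frac{\log2j}{j^2}.
$$
Thus the integral
$$
c:=\int_2^\infty\sum_{p\le X}\frac{c_{Xp,p-1/2}}p\,\theta(X;p)\,\frac{dX}{X^2}
$$
converges absolutely, and its part beyond $x^{1/8}$ is $O(\eps(x))$. The remaining error is $x/\log x$ times a quantity that is
$$
\ll\sum_{1\le j\le\log x}\frac{\log2j}{j^2}\Big(\frac1{\log x}+\frac{j^2}{\log^2x}\Big)\ll\eps(x).\qedhere
$$
\end{proof}

\noindent\textbf{c) Estimation of $h(x)$}

\medskip
The next lemma lets us pass from $I$ to $h$ with no loss in the error term.

\begin{lemma}\label{taub}
For large $x$ and $1\le t\le2$, we have $h(tx)\ge t\,h(x)-O(\Ee(x))$.
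\end{lemma}

\begin{proof}
Put $L=\log x$ and $\Sigma(x)=\Sigma(x;\infty)$. By \eqref{f1} and \eqref{one}, $\Sigma(x)\ll x/L$. We first show that
\begin{equation}\label{taubS}
\Sigma(tx)\ge t\,\Sigma(x)-O(\Ee(x)).
\end{equation}
Let $\beta=1+L^{-2}$. As $\Sigma$ is nondecreasing, we may assume that $t\ge\beta^2$. Put $P_1=\exp(L/(8\log L))$. By \eqref{psi} and \eqref{one}, the primes outside $(P_1,\sqrt x/4]$ contribute $O(x/L^2)$ to $\Sigma(x)$.

Cover $(P_1,\sqrt x/4]$ by the intervals $(P,\beta P]$ with $P=P_1\beta^j\le\sqrt x/4$, $j\ge0$. The corresponding intervals $(tP/\beta,tP]$ are disjoint and lie below $\sqrt x$. If $p\in(P,\beta P]$ and $p'\in(tP/\beta,tP]$, then $p\le p'$ and $x/p\le tx/p'$, so that $h(x/p;p)\le h(tx/p';p')$. By the prime number theorem, the second interval contains $t(1+O(\eps(x)))$ times as many primes as the first, since $1/\log P\ll\eps(x)$. Summing over $P$ proves \eqref{taubS}.

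Now put $\rho=1+L^{-9}$. As $h$ is nondecreasing, we may assume that $t\ge\rho^2$. Applying \eqref{f1}, \eqref{taubS} and \eqref{f2} in turn, we obtain
\begin{align*}
h(tx)&\ge\Sigma(tx/\rho)-O(\Ee(x))\ge t\rho^{-2}\,\Sigma(\rho x)-O(\Ee(x))\\
&\ge t\rho^{-2}h(x)-O(\Ee(x))\ge t\,h(x)-O(\Ee(x)).\qedhere
\end{align*}
\end{proof}

By Lemma~\ref{taub},
\begin{align*}
I(2x)-I(x)&=\int_1^2h(tx)\frac{dt}t\ge h(x)-O(\Ee(x)),\\
I(x)-I(x/2)&=\int_1^2h(x/t)\frac{dt}t\le\frac12h(x)+O(\Ee(x)).
\end{align*}
Together with Lemma~\ref{I}, these inequalities give
\begin{equation}\label{hx}
h(x)=\frac{cx}{\log x}+O(\Ee(x))\qquad(x\ge2).
\end{equation}
We call this constant $c_f$ or $c_g$ according to the relation. From \eqref{one} and $f\le g$ we get $0<c_f\le c_g$.

\section{Estimation of $H(x,y)$}

Theorem~\ref{T1} is trivial for bounded $z$, so in this section $x\ge z$ and $z$ is large. Put
$$
M(x,z)=\frac{cx}{\log z}\,\omega\Big(\frac{\log x}{\log z}\Big),\qquad\Delta=\frac{x\,\eps(z)}{\log z},\qquad Q(x,z)=\sum_{n\in\Nn(x,z)}h(x/n;z).
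$$
Since $|u\omega'(u)|\le1$ for $u>1$, $u\neq2$, we have
\begin{equation}\label{lip}
M(x',z)=M(x,z)+O(\Delta)\qquad(x'\ge z,\ |x'-x|\le x/\log z).
\end{equation}
By \eqref{phiup},
\begin{equation}\label{dyad}
\sum_{N<n\le2N,\ P^-(n)>z}\frac1n\ll\frac1{\log z}\qquad(N\ge1).
\end{equation}
Treating $n=1$ separately and summing over dyadic intervals, we deduce that
\begin{equation}\label{Esum}
\sum_{n\le2x/z,\ P^-(n)>z}\Ee(x/n)\ll\Ee(x)+\frac x{\log z}\sum_{j\ge\log z}\frac{\log j}{j^2}\ll\Delta .
\end{equation}

\noindent\textbf{a) Comparison of $H$ with $Q$}

\begin{prop}\label{HQ}
With $y=x/z$, we have
$$
Q(x,z)\le H(x,y)\le Q\big(x+x(\log z)^{-10},z\big)+O(\Delta).
$$
\end{prop}

\begin{proof}
The sets $n\,\Ss(x/n,z)$, for $n\le x$ with $P^-(n)>z$, partition the integers $\le x$. Taking a longest chain in each of those with $n\le y$ gives the lower bound.

For the upper bound, take at most $y$ disjoint chains of level $x$, and cut every link that changes a prime $>z$. By Lemma~\ref{cut} we obtain at most $3y$ chains, each contained in one set $n\,\Ss(x/n,z)$. Let $k_n$ be the number of chains in that set. We distinguish three ranges of $n$.

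For $n\le y$ we divide by $n$ and apply Proposition~\ref{key} with $X=x/n$ and $w=z$. By \eqref{Esum}, these chains have total length at most
$$
Q\big(x+x(\log z)^{-10},z\big)+6yz(\log z)^{-300}+O(\Delta).
$$
For $y<n\le y\log^2z$, \eqref{few} and \eqref{dyad} give a total length
$$
\ll\frac x{\log z}\cdot\frac{\log\log z}{\log z}+y\sqrt z\ll\Delta .
$$
For $n>y\log^2z$, each chain has length at most $z/\log^2z$, so the total is at most $3x/\log^2z$.
\end{proof}

\noindent\textbf{b) Estimation of $Q(x,z)$}

\begin{prop}\label{Q}
We have $Q(x,z)=M(x,z)+O(\Delta)$.
\end{prop}

\begin{proof}
Let $t\ge z$ and $n\in\Nn(t,z)$. By the definition of $\theta$,
\begin{multline*}
\theta(t/n;P^-(n))-\theta(t/n;z)\\
=h(t/n;P^-(n))-h(t/n;z)-\sum_{z<p\le\min(P^-(n),\sqrt{t/n})}h\Big(\frac t{np};p\Big).
\end{multline*}
As $n$ varies, the products $np$ in the last sum run exactly once through the integers $m>1$ with $z<P^-(m)\le t/m$. These form the set $\Nn(t,z)\setminus\Mm(t,z)$. For $m\in\Mm(t,z)$ we have $h(t/m;P^-(m))=h(t/m)$. Summing over $n$ therefore gives
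$$
Q(t,z)=\sum_{m\in\Mm(t,z)}h(t/m)+\sum_{n\in\Nn(t,z)}\big\{\theta(t/n;z)-\theta(t/n;P^-(n))\big\}.
$$

Let $\delta=1/\log z$ and $x\le t\le(1+\delta)x$. In the first sum $t/m\ge z$, so \eqref{hx} gives $h(t/m)=c\,\pi(t/m)(1+O(\eps(z)))$. By Lemma~\ref{buch} and \eqref{lip}, this sum is $M(x,z)+O(\Delta)$. The second sum is $O(\Delta)$ on average over $t$, by Lemma~\ref{mean} with $\xi=x/n\ge z/2$ and by \eqref{Esum}. Hence
$$
\frac1{\delta x}\int_x^{(1+\delta)x}Q(t,z)\,dt=M(x,z)+O(\Delta).
$$

Since $Q(t,z)$ is nondecreasing in $t$, this gives the required upper bound for $Q(x,z)$. If $x\ge(1+\delta)z$, the same formula at $x/(1+\delta)$ gives the lower bound, in view of \eqref{lip}. If $x<(1+\delta)z$, we use instead $Q(x,z)\ge h(z)$, with \eqref{hx} and \eqref{lip}.
\end{proof}

Propositions~\ref{HQ} and~\ref{Q} and \eqref{lip} show that $H(x,x/z)=M(x,z)+O(\Delta)$. This proves Theorem~\ref{T1}.

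\section{End of the proof of Theorems \ref{T2}, \ref{T3} and \ref{T4}}

\noindent\textbf{a) Chains of equal length}

\medskip
We may assume that $z$ is large, and we keep the notation of Section~6. First,
$$
V(x,z)\le H(x,x/z)=M(x,z)+O(\Delta).
$$
Next put $z'=\min(x,z\log^2z)$ and $y=x/z'$. As $\log z'/\log z=1+O(\eps(z))$ and $|u\omega'(u)|\le1$, Theorem~\ref{T1} gives $H(x,y)=M(x,z)+O(\Delta)$. Cut the chains of an optimal family for $H(x,y)$ into segments of length $z$, discarding fewer than $z$ terms from each chain. The number of terms discarded is less than $yz\le z+x/\log^2z$. Hence
$$
V(x,z)+z>M(x,z)-O(\Delta).
$$
The interval $[V(x,z),V(x,z)+z)$ therefore contains a number of the form $M(x,z)+O(\Delta)$. Since $z$ divides $V(x,z)$, Theorem~\ref{T2} follows.

\medskip
\noindent\textbf{b) Optimality of the error term}

\medskip
The upper bound in Theorem~\ref{T3} follows from Theorem~\ref{T1}. For the lower bound, let $\Cc$ be a longest chain of level $x$, put $L=\log x$, and consider the primes with
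$$
L^{2/3}\sqrt x\le p\le L^{5/6}\sqrt x .
$$
There are fewer than $\sqrt x-1$ of them, and the sum of their reciprocals is asymptotic to $(\log L)/(3L)$. If such a prime divides a term of $\Cc$, it is the greatest prime factor of that term. By \eqref{kp}, this happens for at most $3L^{-2/3}\sqrt x$ primes, whose reciprocals have sum at most $3L^{-4/3}$.

For each of the other primes $p$, multiply a longest chain of level $x/p$ by $p$. The chains obtained are disjoint from $\Cc$, and from each other because $p>\sqrt x$. By \eqref{one},
$$
H(x,\sqrt x)-h(x)\ge\sum_ph(x/p)\gg\frac xL\sum_p\frac1p\gg\frac{x\log L}{L^2}.
$$
This proves Theorem~\ref{T3}.

\medskip
\noindent\textbf{c) Bounded values of $x/y$}

\medskip
The existence of the limits rests on a local decomposition, of the kind used for minimal chain partitions by Mazet \cite{Maz} and McNew \cite{McN}.

Fix $z\ge1$ and $w\ge2$. Partition the integers $\le x$ into the classes $n\,\Ss(x/n,w)$ with $P^-(n)>w$, and call $j=\lfloor x/n\rfloor$ the \emph{type} of the class. The graph induced on a class is determined up to isomorphism by its type. The number of classes of type $j$ satisfies
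$$
N_j(x)\sim\frac x{j(j+1)}\prod_{p\le w}\Big(1-\frac1p\Big)\qquad(x\to\infty).
$$
The classes of type $>J$ contain at most $x\sum_{P^+(d)\le w}1/\max(d,J)$ integers. We choose $J=J(w)$ so that this is at most $x/w$.

Let $x_0$ be large in terms of $w$ and $z$, let $x\ge x_0$, and put $K=\lfloor(1-1/w)x/x_0\rfloor$. Then $KN_j(x_0)\le N_j(x)$ for all $j\le J$. In an optimal family for $H(x_0,x_0/z)$, cut the links that change a prime $>w$; there are at most $2x_0/w$ of them. Then discard the pieces lying in classes of type $>J$. We can place $K$ disjoint copies of what remains in the classes at level $x$. This produces at most $x/z+2x/w$ disjoint chains, which cover at least $K(H(x_0,x_0/z)-x_0/w)$ integers. Keeping only the $\lfloor x/z\rfloor$ longest, we obtain
$$
\liminf_{x\to\infty}\frac{H(x,x/z)}x\ge\frac{1-1/w}{1+2z/w}\Big(\frac{H(x_0,x_0/z)}{x_0}-\frac1w\Big).
$$
Take the upper limit as $x_0\to\infty$, and then let $w\to\infty$. This shows that $\varphi(z)=\lim H(x,x/z)/x$ exists, and clearly $\varphi(z)\ge1/z$.

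The same argument shows that $V(x,z)/x$ converges. In that case we discard every chain with a link that changes a prime $>w$, which costs at most $2zx_0/w$ integers, and we keep all the copies.

It remains to prove the uniform asymptotic formula. For $z\le z'$, keeping the longest chains of a family shows that $\varphi(z')\le\varphi(z)\le(z'/z)\varphi(z')$. So $\varphi$ is continuous. The functions $z\mapsto H(x,x/z)/x$ are monotone, and hence converge to $\varphi$ uniformly on every interval $[1,Z]$. Since $\omega(u)\to e^{-\gamma}$, the ratio of the two sides in Theorem~\ref{T4} tends to $1$ uniformly for $x/y\le Z$.

Letting $x\to\infty$ in Theorem~\ref{T1} gives $\varphi(z)=\{ce^{-\gamma}+O(\eps(z))\}/\log z$ for $z\ge3$. By Theorem~\ref{T1} again, the same ratio is $1+O(\eps(Z))$ for $x/y\ge Z\ge3$. As $Z$ is arbitrary, this completes the proof of Theorem~\ref{T4}.

\end{document}
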